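\documentclass[a4paper,11pt]{amsart}

\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
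\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}

\newcommand{\defeq}{\vcentcolon=}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}

\begin{document}

\title[The parity conjecture in higher rank]{Minimal anticyclotomic twists\\and the parity conjecture in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that every absolutely irreducible conjugate-symplectic geometric $p$-adic Galois representation of a CM field has infinitely many anticyclotomic twists of $p$-power order whose Bloch--Kato Selmer group has dimension $0$ or $1$. This reduces the parity conjecture in sign $-1$ to the non-vanishing of Selmer groups. Using a theorem of Bella\"iche and Chenevier, and under the hypotheses on the discrete spectrum of unitary groups on which that theorem depends, we deduce the parity conjecture for large classes of representations of unbounded dimension over imaginary quadratic fields. As an application, we treat odd symmetric powers of elliptic curves and triple products with a repeated factor.
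\end{abstract}

\maketitle

\section{Introduction}

The parity conjecture predicts that the root number of a self-dual geometric $p$-adic Galois representation determines the dimension of its Bloch--Kato Selmer group modulo $2$. For elliptic curves and (Hilbert) modular forms it is known in great generality, by work of Greenberg (\cite{Gr}), Monsky (\cite{Mon}), Nekov\'a\v{r} (\cite{NekSC}), T.~and V.~Dokchitser (\cite{DD}) and Johansson--Newton (\cite{JN}), among others. In higher rank there are results for abelian varieties with a suitable isogeny (see, \emph{e.g.}, \cite{CFKS}). There are also general \emph{relative} results, due to Mazur--Rubin (\cite{MR07}) and Nekov\'a\v{r} (\cite{NekIII}, \cite{NekLC}), which transport the conjecture along congruences and $p$-adic families. To use the latter one needs a member of the family for which the conjecture is already known. In rank $2$ such a member is supplied by Heegner points. The aim of this article is to supply one in unbounded rank, without Euler systems and without any non-vanishing theorem for $L$-values.

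Our starting point is the \emph{sign conjecture} of \cite{BC}, which asserts only that the Selmer group is non-zero when the root number is $-1$. Cases of it were proved by Skinner--Urban in rank $2$ (\cite{SU}) and by Bella\"iche--Chenevier in higher rank (\cite{BC}). We show that the sign conjecture for all anticyclotomic twists of a representation of root number $-1$ forces its Selmer group to have \emph{odd} dimension. The theorem of Bella\"iche--Chenevier rests on two hypotheses on automorphic representations of definite unitary groups, recalled in Assumption \ref{assBC}. Theorems \ref{thmA} and \ref{thmB} below inherit these hypotheses, while Theorem \ref{thmC} is unconditional.

We begin with elliptic curves. Let $E$ and $E'$ be elliptic curves over $\Q$ and let $N$ be the product of their conductors. Fix a prime $p\nmid 2N$ and an imaginary quadratic field $K$ in which all the prime factors of $Np$ split. Nothing is assumed on the image of the Galois representations, and the reduction at $p$ may be ordinary or supersingular. For odd $d\geq1$ set
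\[
V_d\defeq\bigl(\Sym^dV_pE\bigr)\bigl(\tfrac{1-d}{2}\bigr).
\]
The root number of $V_d$ over $K$ is $(-1)^{(d+1)/2}$.

\begin{itheorem}\label{thmA}
Suppose that Assumption \ref{assBC} holds. The congruence
\[
\dim H^1_f(K,V_d)\equiv\frac{d+1}{2}\pmod 2
\]
holds for all $d\equiv1\pmod4$ and for $d=3$. If $p\leq13$, then it holds for all odd $d$. Moreover, $H^1_f\bigl(K,V_pE\otimes V_pE\otimes V_pE'(-1)\bigr)$ has even dimension, as the parity conjecture predicts.
\end{itheorem}

The result extends to anticyclotomic twists of any infinity type and, apart from the statement for $p\leq13$, to newforms of any even weight (Theorems \ref{thm-forms} and \ref{thm-small}). The Hodge--Tate weights of $V_d$ are among those excluded in \cite[Theorem 8.1.2]{BC}, so that theorem does not apply directly to $V_d$, even to give non-vanishing.

To state the general result, let $K$ be any imaginary quadratic field in which the odd prime $p$ splits. We say that a cuspidal automorphic representation $\pi$ of $\GL_n(\A_K)$ is \emph{of BC type} if it satisfies the conditions imposed in \cite{BC} (Definition \ref{defBC}); in particular, $\pi$ is conjugate self-dual and $4\nmid n$. Write $V_\pi$ for the associated Galois representation and $\varepsilon(\cdot)$ for root numbers.

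\begin{itheorem}\label{thmB}
Suppose that Assumption \ref{assBC} holds. Let $\pi$ be of BC type, with $V_\pi$ absolutely irreducible.
\begin{enumerate}
\item If $\varepsilon(V_\pi)=-1$ or $n$ is odd, then $V_\pi$ satisfies the parity conjecture.
\item Suppose that $\varepsilon(V_\pi)=-1$ and that $V_\pi$ is ramified only at split primes. Then the parity conjecture holds for every conjugate-symplectic representation that is ramified only at split primes and has the same semisimplified reduction as $V_\pi$.
\end{enumerate}
\end{itheorem}

The representations in part (2) need not be automorphic, irreducible or regular, and the only condition at $p$ is that they are de Rham. Both theorems come from the following statement in Galois cohomology.

\begin{itheorem}\label{thmC}
Let $K$ be a CM field, let $p$ be odd and let $V$ be an absolutely irreducible conjugate-symplectic $p$-adic representation of $G_K$. There are infinitely many anticyclotomic characters $\chi$ of $p$-power order, ramified only at split primes and trivial at any prescribed finite set of places, such that
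\[
\dim H^1_f(K,V\otimes\chi)=\begin{cases}0&\text{if $\dim H^1_f(K,V)$ is even},\\[1mm]1&\text{if $\dim H^1_f(K,V)$ is odd}.\end{cases}
\]
\end{itheorem}

Let us comment on the proof and on its antecedents. Lowering Selmer ranks by twisting at well-chosen primes is a method of Mazur--Rubin (\cite{MR10}, \cite{MR18}); see \cite{FN} for recent work on the related problem of rank stability. Its counterpart for level raising is central to \cite{BD} and \cite{Zh}. Such arguments usually take place modulo $p$ and require Galois elements with prescribed eigenvalues. We work instead with a character ramified at two pairs of conjugate primes. The first pair has a negligible effect on the Selmer group. At the second pair, Frobenius acts trivially modulo a high power of $p$, and the character has much smaller order on inertia than on Frobenius. The resulting local condition is a small perturbation of the unramified one, and global reciprocity shows that the perturbation lowers the rank. No hypothesis on the Galois image is needed beyond irreducibility.

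We also record what is not proved. Theorem \ref{thmA} concerns $K$, and we do not separate the contributions of $V_d$ and of its quadratic twist over $\Q$. General triple products, and the remaining $d\equiv3\pmod4$ for large $p$, are out of reach because of the restriction $4\nmid n$ in \cite{BC}. Theorem \ref{thmC} has no such restriction, so any extension of the sign theorem will extend Theorem \ref{thmB}.

\subsection*{Structure of the paper}

Section \ref{sec2} contains the facts we need on parities of Selmer ranks under congruences. In Section \ref{sec3} we prove Theorem \ref{thmC}. Section \ref{sec4} recalls the theorem of Bella\"iche--Chenevier and proves Theorem \ref{thmB}. Modular forms and elliptic curves are the subject of Section \ref{sec5}.

\section{Background on conjugate-symplectic representations}\label{sec2}

In this section and the next, $K$ is a CM field with maximal totally real subfield $F$, and $c\in G_F$ is a complex conjugation. A finite place of $K$ is \emph{split} if it splits in $K/F$, and \emph{non-split} otherwise. The prime $p$ is odd, and $L/\Q_p$ is a finite extension with valuation ring $\cO$ and uniformizer $\varpi$. We enlarge $L$ whenever convenient. We fix a basis of $\Z_p(1)$ and write $h^0$ for $\dim H^0$.

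\subsection{Definition and basic properties}

\begin{definition}
A \emph{conjugate-symplectic representation} is a finite-dimensional continuous $L$-linear representation $V$ of $G_K$, unramified almost everywhere and de Rham above $p$, that carries a perfect symmetric pairing satisfying
\[
(gx,cgc\,y)=\cyc(g)(x,y)\qquad\text{for all $g\in G_K$ and $x,y\in V$}.
\]
\end{definition}

Let $V^c$ be the space $V$ on which $g$ acts as $cgc$. The pairing identifies $V^c$ with $V^*(1)$. The formula $\langle x,cy\rangle\defeq(x,y)$ defines a $G_F$-equivariant symplectic pairing on $\Ind_K^FV=V\oplus cV$, with values in $L(1)$, for which both summands are isotropic. If $V$ is a representation of $G_F$ with a symplectic pairing into $L(1)$, then its restriction to $G_K$ is conjugate-symplectic for $(x,y)\defeq\langle x,cy\rangle$.

In the rest of the paper, an \emph{anticyclotomic character} is a de Rham character $\xi$ of $G_K$ that satisfies $\xi^c=\xi^{-1}$ and is unramified at all non-split places. If $V$ is conjugate-symplectic, then so is $V\otimes\xi$, with the same pairing.

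Let $T\subset V$ be a stable lattice, and set $A\defeq V/T$ and $\overline T\defeq T/\varpi T$. The local conditions $H^1_f(K_v,V)$ of \cite{BK} propagate to $T$ by inverse image, and then to $A$ and $\overline T$ by direct image. The resulting Selmer groups are denoted by $H^1_f(K,\cdot)$. For $v\,|\,p$ let $t_v(V)$ be the $L$-dimension of $D_{\mathrm{dR}}(V|_{G_{K_v}})/\mathrm{Fil}^0$, and let $t_v(V)\defeq0$ for $v\nmid p$. By \cite[\S3]{BK}, the space $H^1_f(K_v,V)$ has dimension $h^0(K_v,V)+t_v(V)$ and is the annihilator of $H^1_f(K_v,V^*(1))$. Since $H^1_f(K_v,T)$ is saturated and its $\varpi$-torsion has dimension $h^0(K_v,\overline T)-h^0(K_v,V)$, we have
\begin{equation}\label{local-dim}
\dim H^1_f(K_v,\overline T)=h^0(K_v,\overline T)+t_v(V).
\end{equation}
Fix a set $\Sigma_p$ containing one place from each pair $\{v,cv\}$ of split places above $p$, and define
\[
r(V)\defeq\dim H^1_f(K,V)-h^0(K,V),\qquad t(V)\defeq\sum_{v\in\Sigma_p}t_v(V),
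\]
\[
\delta(V)\defeq r(V)+t(V)\in\Z/2\Z.
\]
The term $h^0(K,V)$ vanishes if $V$ is irreducible or pure of weight $-1$.

\subsection{Self-dual lattices}

The next lemma is well known in other forms.

\begin{lemma}\label{lattice}
After enlarging $L$, every conjugate-symplectic $V$ has a stable self-dual lattice $T$ such that $\overline T$ is semisimple.
\end{lemma}

\begin{proof} Choose a stable lattice $T_0$ that is maximal among those contained in their dual $T_0^\vee$. Let $j\geq0$ be minimal with $\varpi^jT_0^\vee\subset T_0$. If $j\geq2$, then the pairing is integral on $T_0+\varpi^{j-1}T_0^\vee$, contradicting maximality. So $j\leq 1$, and an orthogonal basis of $T_0$ shows that $T_0+\sqrt\varpi\,T_0^\vee$ is self-dual over $L(\sqrt\varpi)$.

Now let $T$ be stable and self-dual, and suppose that $\overline T$ is not semisimple. Its radical is the orthogonal complement of its socle, so $N\defeq\soc\overline T\cap\rad\overline T$ is a non-zero isotropic submodule. Since $p$ is odd, we can write $T=X\oplus Y\oplus X'$, where $X$ lifts $N$, the summands $X$ and $X'$ are isotropic and dual to each other, and $Y$ is orthogonal to both. The Galois action is block upper triangular modulo $\varpi$. Therefore
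\[
\varpi^{-1/3}X\oplus Y\oplus\varpi^{1/3}X'
\]
is a stable self-dual lattice over $L(\varpi^{1/3})$, with reduction $N\oplus N^\perp/N\oplus\overline T/N^\perp$. The socle of this reduction contains $N\oplus(\soc\overline T)/N\oplus\overline T/N^\perp$, so it has larger dimension than $\soc\overline T$. After finitely many such steps the reduction is semisimple. \end{proof}

\subsection{Parity and congruences}

The arguments in this subsection are those of \cite{MR07} and \cite{NekLC}. They are particularly simple here because local conditions are only changed at split places.

\begin{lemma}\label{flach}
If $T$ is a stable self-dual lattice in $V$, then
\[
r(V)\equiv\dim H^1_f(K,\overline T)-h^0(K,\overline T)\pmod2.
\]
\end{lemma}

\begin{proof} By Shapiro's lemma and \cite[Theorems 1 and 2]{Fl}, applied to $\Ind_K^FT$, the quotient of $H^1_f(K,A)$ by its maximal divisible submodule carries a perfect skew-symmetric pairing, which is $\cO$-bilinear by functoriality. As $p$ is odd, this quotient has the form $M\oplus M$. Hence $\dim H^1_f(K,A)[\varpi]\equiv\dim H^1_f(K,V)\pmod 2$. Now use the exact sequence
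\[
0\longrightarrow H^0(K,A)/\varpi\longrightarrow H^1_f(K,\overline T)\longrightarrow H^1_f(K,A)[\varpi]\longrightarrow0,
\]
whose first term has dimension $h^0(K,\overline T)-h^0(K,V)$. \end{proof}

\begin{proposition}\label{congruence}
Let $V$ and $V'$ be conjugate-symplectic. Then $\delta(V)=\delta(V')$ in each of the following cases:
\begin{enumerate}
\item $V'=V\otimes\xi$ for an anticyclotomic character $\xi:G_K\to1+\varpi\cO$;
\item all places above $p$ are split, $V$ and $V'$ are unramified at all non-split places, and they have the same semisimplified reduction.
\end{enumerate}
\end{proposition}

\begin{proof} Choose a finite set $\Sigma\supset\Sigma_p$ of split places, disjoint from $c\Sigma$, such that $\Sigma\cup c\Sigma$ contains all split places where $V$ or $V'$ ramifies. Let $T$ be as in Lemma \ref{lattice}. Let $\mathcal G$ be the Selmer structure on $\overline T$ that is zero at $\Sigma$, is the full local cohomology at $c\Sigma$, and is $H^1_f$ elsewhere. Both $\mathcal G$ and $H^1_f$ define self-dual Selmer structures on $\Ind_K^F\overline T$. By \cite[Theorem 1.4]{MR07}, whose proof is valid over any finite field of odd characteristic, the dimensions of the two Selmer groups differ modulo $2$ by the sum over all places of the codimension of $H^1_f\cap H^1_{\mathcal G}$ in $H^1_f$. This sum is $\sum_{v\in\Sigma}\dim H^1_f(K_v,\overline T)$. So \eqref{local-dim} and Lemma \ref{flach} give
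\begin{equation}\label{delta-formula}
\delta(V)\equiv\dim H^1_{\mathcal G}(K,\overline T)+h^0(K,\overline T)+\sum_{v\in\Sigma}h^0(K_v,\overline T)\pmod2.
\end{equation}
The right-hand side depends only on the module $\overline T$ and on its local conditions at the non-split places.

In case (1) take $T'\defeq T\otimes\xi$. At a non-split place $v$ the relation $\xi^c=\xi^{-1}$ gives $\xi(\Fr_v)^2=1$, so $\xi$ is trivial on $G_{K_v}$ and the local conditions for $T$ and $T'$ agree. In case (2) take $T'$ as in Lemma \ref{lattice}. Then $\overline T\simeq\overline T{}'$, and both local conditions at a non-split place are the unramified ones. In either case \eqref{delta-formula} proves the claim. \end{proof}

\section{Anticyclotomic twists of minimal rank}\label{sec3}

Fix a finite set $S$ of places of $K$ that is stable under $c$, contains the places above $p\infty$, and is large enough that $\cO_{K,S}$ has trivial class group. We call an anticyclotomic character \emph{admissible} if it has $p$-power order and is trivial on $G_{K_v}$ for all $v\in S$. By part (1) of Proposition \ref{congruence},
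\begin{equation}\label{twist-parity}
r(V\otimes\chi)\equiv r(V)\pmod2\qquad\text{for all admissible $\chi$}.
\end{equation}

\subsection{Admissible characters}

For $k\geq1$ let $K_k$ be the field generated over $K$ by the $p^k$-th roots of all the elements of $\cO_{K,S}^\times$, and set $K_\infty\defeq\bigcup_kK_k$. These fields are Galois over $F$ and unramified over $K$ outside $S$.

\begin{lemma}\label{characters}
Let $\lambda\notin S$ be a split place that splits completely in $K_k$. There is a homomorphism $\phi_\lambda:G_K\to\Z/p^k\Z$ with $\phi_\lambda^c=-\phi_\lambda$ that is surjective on the inertia groups at $\lambda$ and $c\lambda$, is unramified elsewhere, and vanishes on $G_{K_v}$ for all $v\in S$.
\end{lemma}

\begin{proof} The quotient of the id\`ele class group by $\prod_{v\in S}K_v^\times\times\prod_{v\notin S\cup\{\lambda\}}\cO_{K_v}^\times$ is $\cO_{K_\lambda}^\times/\cO_{K,S}^\times$. By hypothesis it surjects onto $\Z/p^k\Z$. Let $\psi$ be the character of $G_K$ given by class field theory, and set $\phi_\lambda\defeq\psi-\psi^c$. \end{proof}

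\begin{definition}
An absolutely irreducible conjugate-symplectic representation $V$ is \emph{marked} if the inertia group at every place outside $S$ acts on $V$ by scalars of $p$-power order, and at least one of these groups acts non-trivially.
\end{definition}

If $V$ is marked, then some inertia element $\tau\in G_{K_\infty}$ acts on $V$ as a $p$-power root of unity $\zeta\neq1$. It acts on $V^c\simeq V^*(1)$ as $\zeta^{-1}$, so $V\not\simeq V^c$.

\subsection{Choice of a Galois element}

Let $V$ be marked, with $r\defeq r(V)\geq2$, and let $T$ be a stable self-dual lattice. Choose a complement $\mathcal H\simeq\cO^r$ to the torsion submodule of $H^1_f(K,T)$, and linearly independent elements $x_1,x_2\in\mathcal H$. For $x\in\mathcal H$, the formula $x^c(g)\defeq x(cgc)$ defines a class in $H^1_f(K,T^c)$. Let $\Omega$ be the compositum of $K_\infty$ with the field cut out by $V$. Then $G_\Omega$ acts trivially on $T$ and $T^c$, so $x$ and $x^c$ restrict to homomorphisms on $G_\Omega$. For $g\in G_\Omega$ define a bilinear form on $\mathcal H$ by
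\[
b_g(x,y)\defeq\bigl(x(g),y(cgc)\bigr)\in\cO.
\]

\begin{lemma}\label{element}
There exists $g\in G_\Omega$ such that $\Delta\defeq b_g(x_1,x_2)^2-b_g(x_2,x_1)^2\neq0$.
\end{lemma}

\begin{proof} The image of $\tau$ in $\Gal(\Omega/K)$ is central and acts on $V$ and $V^c$ by scalars different from $1$. Hence $H^1(\Omega/K,V)=H^1(\Omega/K,V^c)=0$, and restriction to $G_\Omega$ is injective on $H^1(K,V)$ and $H^1(K,V^c)$. Consider the homomorphism
\[
(x_1,x_2,x_1^c,x_2^c):G_\Omega\longrightarrow V^2\oplus(V^c)^2.
\]
The $L$-span of its image is stable under $G_K$. If it were a proper subspace, then it would be killed by a non-zero equivariant map to $V$ or to $V^c$. As $V$ and $V^c$ are absolutely irreducible and not isomorphic, this would give a linear relation between $x_1$ and $x_2$. So the image spans and, being a subgroup, is Zariski dense. Finally, $\Delta$ is the value at $g$ of a non-zero polynomial function on $V^2\oplus(V^c)^2$. \end{proof}

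\subsection{Lowering the rank}

\begin{proposition}\label{lowering}
If $V$ is marked and $r(V)\geq2$, then there is an admissible character $\chi$ such that $V\otimes\chi$ is marked and $r(V\otimes\chi)<r(V)$.
\end{proposition}

\begin{proof} Keep the notation above, fix $g$ as in Lemma \ref{element} and write $b\defeq b_g$. Lengths and valuations are normalized by $\length(\cO/p\cO)=\ord_p(p)=1$. Let $P_0$ be the finite set of places outside $S$ where $V$ ramifies. The proof has five steps.

\texttt{Step 1.} We fix some constants. For $m\geq1$ let $H_m\subset H^1(K,A[p^m])$ be the inverse image of $H^1_f(K,A)$, and let $H_m^0\subset H_m$ consist of the classes $p^{-m}x$ with $x\in\mathcal H$. The group $H^0(K,A)$ is finite, and the image of $H^1_f(K,V)$ has finite index in $H^1_f(K,A)$. Hence there are integers $e,C_0\geq0$, independent of $m$, such that $p^eH_m\subset H_m^0$ and $H_m$ is generated by $C_0$ elements. Choose an integer $a$ and define $C$ and $m$ by
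\[
a>e+\ord_p(\Delta),\qquad C\defeq C_0+2(\#P_0+4)\dim V,\qquad m\defeq C(2a+1).
\]

\texttt{Step 2.} We choose the auxiliary places. Let $\Omega'/K$ be the finite Galois extension generated by $K_{2m}$ and by the fields cut out, modulo $p^{2m}$, by $T$, $T^c$ and the classes $x,x^c$ for $x\in\mathcal H$. It is unramified outside $S\cup P_0$. By the Chebotarev theorem, there is a split place $\mu\notin S\cup P_0$ whose Frobenius in $\Gal(\Omega'/K)$ is conjugate to $\tau$. Lemma \ref{characters} gives $\phi_\mu:G_K\to\Z/p^{m+a}\Z$. The field cut out by $\phi_\mu$ is totally ramified at $\mu$, so it is linearly disjoint from $\Omega'$. Put $P\defeq P_0\cup\{\mu,c\mu\}$. We can therefore find a split place $\lambda\notin S\cup P$ and a Frobenius element $\Fr_\lambda\in G_K$ such that
\[
\Fr_\lambda|_{\Omega'}=g|_{\Omega'},\qquad\phi_\mu(\Fr_\lambda)=1.
\]
Set $\Fr_{c\lambda}\defeq c\Fr_\lambda c$. Lemma \ref{characters} also applies to $\lambda$, and we define
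\[
\phi\defeq\phi_\mu+p^a\phi_\lambda:G_K\longrightarrow\Z/p^{m+a}\Z.
\]
For $v\in\{\lambda,c\lambda\}$ the group $G_{K_v}$ acts trivially on $A[p^{2m}]$, the element $\phi(\Fr_v)$ is a unit, and $\phi$ maps the inertia group $I_v$ onto $p^a\Z/p^{m+a}\Z$.

Let $\nu(X)\defeq(X^{p^{m+a}}-1)/(X^{p^a}-1)$. For each root $\eta$ of $\nu$, the character $\eta^\phi$ is admissible and $V\otimes\eta^\phi$ is marked. Arguing by contradiction, we suppose that
\begin{equation}\label{contrary}
r(V\otimes\eta^\phi)\geq r\qquad\text{for all roots $\eta$ of $\nu$}.
\end{equation}

\texttt{Step 3.} We construct a large submodule of $H^1(K,A[p^m])$. Let $R\defeq\cO[\sigma]/(\nu(\sigma))$, on which $\gamma\in G_K$ acts as $\sigma^{\phi(\gamma)}$, and let $B\defeq A\otimes_\cO R$. Write $\nu(X)=p^m+(X-1)\theta(X)$. Since $R/(\sigma-1)=\cO/p^m\cO$, there is an exact sequence of Galois modules
\begin{equation}\label{sequence}
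0\longrightarrow A[p^m]\xrightarrow{\,u\,\mapsto\,u\otimes\theta(\sigma)\,}B\xrightarrow{\,\sigma-1\,}B\longrightarrow0.
\end{equation}
Let $D\subset H^1(K,B)$ be the image of $H^1_f(K,V\otimes R)$, and let $\cS\subset H^1(K,A[p^m])$ be the inverse image of $D$. By \eqref{sequence}, the module $\cS$ surjects onto $D[\sigma-1]$. Now $D$ is the quotient of $H^1_f(K,V\otimes R)$ by a lattice, so the length of $D[\sigma-1]$ is the valuation of the determinant of $\sigma-1$ on this space. By \eqref{contrary},
\begin{equation}\label{large}
\length(\cS)\geq\sum_{\nu(\eta)=0}r(V\otimes\eta^\phi)\ord_p(\eta-1)\geq r\ord_p\bigl(\nu(1)\bigr)=rm.
\end{equation}

\texttt{Step 4.} We claim that the localizations of a class $s\in\cS$ have the following properties:
\begin{enumerate}
\item if $v\notin P\cup\{\lambda,c\lambda\}$, then $s_v$ maps to $H^1_f(K_v,A)$;
\item if $v\in P$, then $ps_v=0$;
\item if $v\in\{\lambda,c\lambda\}$, then $s_v$ is the homomorphism $\gamma\mapsto\phi(\gamma)u_v$ for some $u_v\in A[p^m]$.
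\end{enumerate}

If $v\in S$, then $G_{K_v}$ acts trivially on $R$. Since $\theta$ is monic of degree less than $\deg\nu$, some $\cO$-linear map $R\to\cO$ sends $\theta(\sigma)$ to $1$. The induced $G_{K_v}$-equivariant map $B\to A$ is the inclusion on $A[p^m]$ and respects $H^1_f$, which gives (1). If $v\notin S\cup P\cup\{\lambda,c\lambda\}$, then $B$ is unramified at $v$ and the image of $s_v$ in $H^1(K_v,B)$ is unramified. So $s_v$ is unramified, and (1) follows again.

If $v\in P\cup\{\lambda,c\lambda\}$, then $(V\otimes R)^{I_v}=0$, so $D$ is locally trivial at $v$. Hence $s_v$ is the image of some $u_v\in H^0(K_v,B)$ under the connecting map of \eqref{sequence}. For $v\in P_0$, an element of $I_v$ acts on $B$ as a non-trivial $p$-power root of unity, so $pu_v=0$. For $v\in\{\mu,c\mu\}$ we have $B^{I_v}=A[p^m]$, on which Frobenius acts as $\zeta^{\pm1}$, so again $pu_v=0$. This proves (2).

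Let $v\in\{\lambda,c\lambda\}$. Then $B^{I_v}=B[\sigma^{p^a}-1]$ is killed by $p^m$, because $\nu(X)\equiv p^m$ modulo $X^{p^a}-1$. On $B[p^{2m}]$ the group $G_{K_v}$ acts through $\sigma^\phi$. As $\phi(\Fr_v)$ is a unit, we get $u_v\in B[\sigma-1]=A[p^m]$. Write $u_v=(\sigma-1)w$. The element $w$ is killed by $(\sigma-1)^2$, hence by $p^{2m}$. Therefore $\gamma w-w=(\sigma^{\phi(\gamma)}-1)w=\phi(\gamma)u_v$ for all $\gamma\in G_{K_v}$, which is (3).

\texttt{Step 5.} We apply global reciprocity. By (1), the classes in $\cS$ that are locally trivial at $P\cup\{\lambda,c\lambda\}$ lie in $H_m$. For $v\nmid p$ the module $H^1(K_v,A[p^m])$ is generated by $2\dim V$ elements, as the tame Galois group has two generators. So $\cS$ is generated by $C$ elements. It is killed by $p^m$, and \eqref{large} shows that its $r$-th largest cyclic summand has length at least $m/C=2a+1$. Multiplying by $p$ and using (2), we find a submodule
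\[
\cS'\simeq(\cO/p^{2a}\cO)^r
\]
of $\cS$ that is locally trivial at $P$. Set $Z\defeq p^a\cS'\simeq(\cO/p^a\cO)^r$.

Take $s\in\cS'$ and let $z\defeq p^as$. For $v\in\{\lambda,c\lambda\}$ and $\iota\in I_v$, property (3) gives
\begin{equation}\label{perturbation}
s(\iota)=\frac{\phi(\iota)}{\phi(\Fr_v)}\,s(\Fr_v).
\end{equation}
Since $p^a$ divides $\phi(\iota)$, the class $z$ is unramified at $v$. Thus $Z\subset H_m$. It follows that $p^eZ$ is a free $\cO/p^{a-e}\cO$-module of rank $r$ inside $H_m^0$, which is generated by $r$ elements. Hence $p^eZ=H_m^0[p^{a-e}]$, and in particular
\begin{equation}\label{contains}
p^{e-a}x\in Z\qquad\text{for all $x\in\mathcal H$}.
\end{equation}

Now let $y\in\mathcal H$. The module $T^c/p^mT^c$ is the Cartier dual of $A[p^m]$, so the local Tate pairings of $s$ with $y^c$ add up to zero. They vanish at $P$ by the choice of $\cS'$, and outside $P\cup\{\lambda,c\lambda\}$ by (1). At $v\in\{\lambda,c\lambda\}$ the Galois action is trivial and $y^c$ is unramified. So the local pairing is $\bigl(s(\iota_v),y^c(\Fr_v)\bigr)$ for a suitable generator $\iota_v$ of the pro-$p$ tame inertia group. By \eqref{perturbation}, we have $s(\iota_v)=\alpha_vz(\Fr_v)$ for some $\alpha_v\in\Z_p^\times$ independent of $s$. Therefore
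\[
\alpha_\lambda\bigl(z(\Fr_\lambda),y(\Fr_{c\lambda})\bigr)+\alpha_{c\lambda}\bigl(z(\Fr_{c\lambda}),y(\Fr_\lambda)\bigr)=0\quad\text{in $L/\cO$}
\]
for all $z\in Z$. By \eqref{contains}, the choice of $\Fr_\lambda$ and the symmetry of the pairing, we get
\[
h(x,y)\defeq\alpha_\lambda b(x,y)+\alpha_{c\lambda}b(y,x)\equiv0\pmod{p^{a-e}}\qquad\text{for all $x,y\in\mathcal H$}.
\]
But $b(x_1,x_2)h(x_1,x_2)-b(x_2,x_1)h(x_2,x_1)=\alpha_\lambda\Delta$. So $p^{a-e}$ divides $\Delta$, contradicting the choice of $a$. Hence \eqref{contrary} is false. \end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Take $S$ to contain the prescribed places and those where $V$ ramifies. Lemma \ref{characters} with $k=1$ gives an admissible character $\chi_0$ of order $p$ that is ramified at some place, and $V\otimes\chi_0$ is marked. Applying Proposition \ref{lowering} repeatedly, we reach an admissible $\chi$ such that $V\otimes\chi$ is marked and $r(V\otimes\chi)\leq1$. The value of $r(V\otimes\chi)$ is then determined by \eqref{twist-parity}. Since $\chi$ is ramified at some place outside $S$, enlarging $S$ yields infinitely many such characters. \qed

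\section{The parity conjecture}\label{sec4}

From now on, $K$ is imaginary quadratic and $p=\p\bar\p$ splits in $K$. We fix an isomorphism $\overline\Q_p\simeq\C$ and take $\Sigma_p=\{\p\}$.

\subsection{Root numbers}

Let $V$ be conjugate-symplectic of dimension $n$. Its root number is the product $\varepsilon(V)\defeq\prod_v\varepsilon_v(V,\psi_v)$ of the central local constants of its local parameters, which we normalize to be conjugate self-dual. We take the additive character $\psi$ to be trivial on $K+\A_\Q$. The parameter at infinity is $\bigoplus_{i=1}^n(z/\bar z)^{a_i}$, where the $a_i\in\frac12+\Z$ are determined by the Hodge--Tate weights. With the appropriate labelling of $\p$, exactly $t(V)$ of them are negative. The \emph{parity conjecture} for $V$ is the equality
\[
(-1)^{r(V)}=\varepsilon(V).
\]

\begin{lemma}\label{root}
For a suitable $\psi$, independent of $V$, we have
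\[
\varepsilon(V)=(-1)^{t(V)}\prod_{v\text{ non-split}}\varepsilon_v(V,\psi_v).
\]
If $V$ is unramified at all non-split places, then $\varepsilon(V)=(-1)^{t(V)}$, so the parity conjecture for $V$ is equivalent to $\delta(V)=0$.
\end{lemma}

\begin{proof} Two conjugate split places together contribute $\varepsilon(M,\psi_v)\varepsilon(M^\vee,\psi_v^{-1})=1$. After replacing $\psi$ by $\psi^{-1}$ if necessary, the local constant of $(z/\bar z)^a$ is the sign of $a$ (\cite[\S2]{GGP2}). This gives the formula.

Suppose that $V$ is unramified at all non-split places, and let $v$ be one of them. The parameter $M_v$ is a sum of unramified characters and is conjugate-symplectic in the sense of \cite[\S3]{GGP1}. Its constituents that are not conjugate self-dual come in pairs, and its conjugate-orthogonal constituents have even multiplicity. The only remaining character is the unramified quadratic one, when $v$ is inert. Taking $v$ ramified over $\Q$ shows that $n$ is even, so this character has even multiplicity as well. Thus $M_v\simeq M\oplus(M^c)^\vee$ for some $M$, and $\varepsilon_v(V,\psi_v)=1$ by \cite[Proposition 5.1]{GGP1}. \end{proof}

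\subsection{The theorem of Bella\"iche--Chenevier}

\begin{definition}\label{defBC}
A tempered cuspidal automorphic representation $\pi$ of $\GL_n(\A_K)$ is \emph{of BC type} if
\begin{enumerate}
\item $4\nmid n$ and $\pi^c\simeq\pi^\vee$;
\item the parameter of $\pi_\infty$ is $\bigoplus_i(z/\bar z)^{a_i}$ with distinct $a_i\in\frac12+\Z$, none equal to $\pm\frac12$;
\item $\pi$ is unramified above $p$;
\item at each non-split place $v$, the representation $\pi_v$ satisfies condition (iii) of \cite[\S6.9.1]{BC}.
\end{enumerate}
\end{definition}

We use only two features of (4). It is a condition on $\pi_v$ alone, and for even $n$ it holds if $\pi_v$ is unramified with trivial central character. No condition is imposed at the split places not dividing $p$. Temperedness follows from (1) and (2), by \cite{Car}.

Attached to $\pi$ is a geometric representation $V_\pi$ of $G_K$, crystalline above $p$ and compatible with the local Langlands correspondence (\cite{CH}, \cite{Car}). We normalize it so that $V_\pi^c\simeq V_\pi^*(1)$, and then $\varepsilon(V_\pi)=\varepsilon(\pi,\frac12)$. If $V_\pi$ is absolutely irreducible, then the pairing realizing this isomorphism is symmetric, by the main theorem of \cite{BCsign}. So $V_\pi$ is conjugate-symplectic.

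\begin{assumption}\label{assBC}
The hypotheses $\mathrm{AC}(\pi)$ and $\mathrm{Rep}(n+2)$ of \cite[\S\S6.8--6.9]{BC} hold for all $\pi$ of BC type.
\end{assumption}

Both hypotheses concern the definite unitary group in $n+2$ variables that is quasi-split at all finite places. The first says that an explicit non-tempered representation of this group, built from $\pi$, is automorphic when $\varepsilon(\pi,\frac12)=-1$. It is an instance of Arthur's multiplicity formula (\cite[Appendix A]{BC}). The second attaches Galois representations with the expected local properties to the automorphic representations of this group. The endoscopic classification of unitary groups has since been developed in \cite{Mok}, \cite{KMSW} and \cite{CZ}. We do not carry out the deduction of Assumption \ref{assBC} from those works, and keep it as a hypothesis for the rest of the paper.

\begin{theorem}[Bella\"iche--Chenevier]\label{thmBC}
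If $\pi$ is of BC type and $\varepsilon(V_\pi)=-1$, then $H^1_f(K,V_\pi)\neq0$.
\end{theorem}

\begin{proof} This is \cite[Theorem 8.1.2]{BC}. \end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Suppose first that $\varepsilon(V_\pi)=-1$. If $r(V_\pi)$ were even, then Theorem \ref{thmC} would give an admissible $\chi$ with $H^1_f(K,V_\pi\otimes\chi)=0$. The character $\chi$ is trivial above $p\infty$ and at all non-split places. So $\pi\otimes\chi$ is of BC type, and its root number is $-1$ by Lemma \ref{root}. This contradicts Theorem \ref{thmBC}. Hence $r(V_\pi)$ is odd.

Next suppose that $n$ is odd and $\varepsilon(V_\pi)=1$. Let $h_K$ be the class number of $K$. The rule $\mathfrak a\mapsto(\alpha/\bar\alpha)^{12}$, where $\mathfrak a^{h_K}=(\alpha)$, defines an everywhere unramified Hecke character. Taking powers, we obtain unramified Hecke characters $\xi$ of infinity type $(z/\bar z)^j$, with $j$ of either sign and $|j|$ arbitrarily large, whose $p$-adic avatars are anticyclotomic with values in $1+\varpi\cO$. For $|j|$ large, $\pi\otimes\xi$ is of BC type, and $t(V_\pi\otimes\xi)$ is $0$ or $n$ according to the sign of $j$. Since $n$ is odd, we can arrange that
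\[
t(V_\pi\otimes\xi)\not\equiv t(V_\pi)\pmod2.
\]
As $\xi$ is trivial at the non-split places, Lemma \ref{root} gives $\varepsilon(V_\pi\otimes\xi)=-1$. So $r(V_\pi\otimes\xi)$ is odd by the first case, and $r(V_\pi)$ is even by part (1) of Proposition \ref{congruence}. This proves (1).

In the situation of (2), part (1) and Lemma \ref{root} give $\delta(V_\pi)=0$. If $V$ is as in the statement, then $\delta(V)=0$ by part (2) of Proposition \ref{congruence}. By Lemma \ref{root} again, this is the parity conjecture for $V$. \qed

\section{Modular forms and elliptic curves}\label{sec5}

Let $N\geq1$ be prime to $p$ and suppose that all prime factors of $N$ split in $K$. In this section, a \emph{newform} is a cuspidal newform of even weight, trivial character and level dividing $N$. We denote by $V_f$ the twist of its Galois representation that has determinant $\cyc$. For newforms $f,g$ and even $n\geq2$ set
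\[
U_n(f)\defeq(\Sym^{n-1}V_f)(1-n/2),\qquad W(f,g)\defeq(\Sym^2V_f)(-1)\otimes V_g.
\]
These representations are pure of weight $-1$ and carry symplectic pairings into $L(1)$. Their restrictions to $G_K$ are conjugate-symplectic and unramified at all non-split places, with $t(U_n(f))=n/2$ and $t(W(f,g))=3$.

\subsection{Congruent lifts}

The following lemma rests on the fact that the local components of Hecke algebras modulo $p$ grow with the weight (\emph{cf.} \cite{Joc}).

\begin{lemma}\label{lift-form}
For every newform $f$ there are non-CM newforms $f'$ of arbitrarily large weight such that $V_f$ and $V_{f'}$ have the same semisimplified reduction.
\end{lemma}

\begin{proof} Let $k$ be the weight of $f$ and let $Q$ be the cardinality of $\cO/\varpi\cO$. The Eisenstein series of level $1$ and weight $2(p-1)$ with constant term $1$ is congruent to $1$ modulo $p$. Fix $J\geq1$. For $0\leq j\leq J$, multiplying $f^{Q^j}$ by a power of this series gives a cusp form on $\Gamma_0(N)$ of weight $k'\defeq kQ^J$, whose $q$-expansion reduces to $\bar f(q^{Q^j})$. These $J+1$ reductions are linearly independent and have the same eigenvalues as $\bar f$ under the operators $T_\ell$ with $\ell\nmid Np$. So the eigenforms in $S_{k'}(\Gamma_0(N))$ with these residual eigenvalues span a space of dimension greater than $J$.

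On the other hand, the dimension of the CM subspace of $S_{k'}(\Gamma_0(N))$ is bounded in terms of $N$. Indeed, only finitely many fields and conductors can occur, and the number of Hecke characters with given conductor and infinity type is at most a ray class number. For large $J$ we therefore find a non-CM newform $f'$ of weight $k'$ congruent to $f$ away from $Np$. Since $p-1$ divides $(k'-k)/2$, the self-dual twists are congruent too. \end{proof}

\begin{lemma}\label{lift-char}
Every anticyclotomic character $\xi$ is congruent modulo $\varpi$ to an anticyclotomic character whose associated Hecke character is unramified above $p$.
\end{lemma}

\begin{proof} Let $\mathfrak q\nmid6p$ be a split prime. There is a Hecke character $\kappa$ of infinity type $(1,0)$ and conductor dividing $\mathfrak q$. Let $\xi_1$ be the $p$-adic avatar of $\kappa/\kappa^c$. On the inertia group at $\p$, the reduction of $\xi_1$ is the mod $p$ cyclotomic character or its inverse. Hence, for some $j$, the reduction of $\xi\xi_1^{-j}$ is unramified at $\p$, and then also at $\bar\p$. The product of its Teichm\"uller lift with $\xi_1^j$ has the required properties. \end{proof}

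\subsection{Symmetric powers and triple products}

\begin{theorem}\label{thm-forms}
Let $f,g$ be newforms and let $\xi$ be an anticyclotomic character. The parity conjecture over $K$ holds for $V\otimes\xi$ when $V$ is one of the following:
\begin{enumerate}
\item $U_n(f)$ with $n\equiv2\pmod4$;
\item $W(f,g)$;
\item $U_4(f)$ or $V_f\otimes V_f\otimes V_g(-1)$.
\end{enumerate}
\end{theorem}

\begin{proof} By Lemma \ref{root}, we must show that $\delta(V\otimes\xi)=0$. By part (2) of Proposition \ref{congruence} and Lemmas \ref{lift-form} and \ref{lift-char}, we may assume that
\begin{itemize}
\item $\xi$ comes from a Hecke character that is unramified above $p$, of infinity type $(z/\bar z)^j$;
\item $f$ and $g$ are non-CM, of weights $k$ and $k'$ with $k>k'\geq2|j|+4$.
\end{itemize}
In case (1), the symmetric power $\Pi\defeq\Sym^{n-1}\pi_f$ is a cuspidal automorphic representation of $\GL_n(\A_\Q)$, by Newton--Thorne (\cite{NT}). In case (2), the product $\Pi\defeq\Sym^2\pi_f\boxtimes\pi_g$ is automorphic on $\GL_6(\A_\Q)$, by Kim--Shahidi (\cite{KS}). It is cuspidal by \cite{RW}, because $g$ is non-CM and $\Sym^2\pi_f$ is not a twist of $\Sym^2\pi_g$. In both cases $\Pi$ is unramified at the primes that ramify in $K$, so it is not isomorphic to its twist by the quadratic character of $K$. Its base change $\Pi_K$ is therefore cuspidal (\cite{AC}).

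Set $\pi\defeq\Pi_K\otimes\xi$. The numbers $a_i-j$ are
\[
\pm\tfrac{k-1}2,\ \pm\tfrac{3(k-1)}2,\ \dots,\ \pm\tfrac{(n-1)(k-1)}2
\]
in case (1), and
\[
\pm\tfrac{k'-1}2,\quad (k-1)\pm\tfrac{k'-1}2,\quad -(k-1)\pm\tfrac{k'-1}2
\]
in case (2). So the $a_i$ are distinct, satisfy $|a_i|\geq\frac32$, and exactly half of them are negative. At the non-split places $\pi$ is unramified with trivial central character. Thus $\pi$ is of BC type, and $\varepsilon(V_\pi)=-1$ by Lemma \ref{root}, since half the dimension is odd.

It remains to see that $V_\pi=V\otimes\xi$ is absolutely irreducible. By \cite{Rib}, the Zariski closure of the image of $G_K$ on each of $V_f$ and $V_g$ contains $\SL_2$. Since $k\neq k'$, the two adjoint representations have different Hodge--Tate weights, so Goursat's lemma shows that the closure of the joint image contains $\SL_2\times\SL_2$. This gives irreducibility, and Theorem \ref{thmB} proves (1) and (2).

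Finally, $\delta$ is additive in direct sums. So (3) follows from the decompositions
\[
W(f,f)\simeq U_4(f)\oplus U_2(f),\qquad V_f\otimes V_f\otimes V_g(-1)\simeq W(f,g)\oplus U_2(g).\qedhere
\]
\end{proof}

\subsection{Elliptic curves}

When the residual representation is defined over $\F_p$, relations among the symmetric powers modulo $p$ give more cases with $4\,|\,n$. Set $p^*\defeq(-1)^{(p-1)/2}p$.

\begin{theorem}\label{thm-small}
Let $f$ be the newform of an elliptic curve over $\Q$ and let $\xi$ be an anticyclotomic character. The parity conjecture over $K$ holds for $U_n(f)\otimes\xi$ whenever $n\equiv0,\pm4\pmod{p^*-1}$. In particular, if $p\leq13$, then it holds for all even $n$.
\end{theorem}

\begin{proof} Let $u_n$ be the class of the reduction of $U_n(f)$ in the Grothendieck group, and set $u_0\defeq0$ and $u_{-n}\defeq-u_n$. Let $\eta$ be the quadratic character of $\Q(\sqrt{p^*})$, whose restriction to $G_K$ is anticyclotomic. We claim that
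\begin{equation}\label{brauer}
u_{i+p}+u_{i-p}=\eta\cdot(u_{i+1}+u_{i-1})\qquad\text{for all odd $i$}.
\end{equation}
Consider a semisimple element of $\GL_2(\F_p)$, and let $\alpha,\beta$ be the Teichm\"uller lifts of its eigenvalues. Write $\alpha=sx$ and $\beta=sx^{-1}$. The Brauer character of $u_n$ takes the value $s(x^n-x^{-n})/(x-x^{-1})$, read as a Laurent polynomial in $x$, and $\eta$ takes the value $s^{p-1}=\pm1$. The equality $\alpha^p+\beta^p=\alpha+\beta$ gives $x^p+x^{-p}=s^{p-1}(x+x^{-1})$. Multiplying by $s(x^i-x^{-i})/(x-x^{-1})$ proves \eqref{brauer}.

Let $\mathcal N\subset2\Z$ consist of $0$ and of the $n$ such that $\delta(U_{|n|}(f)\otimes\xi)=0$ for \emph{all} anticyclotomic $\xi$. By Theorem \ref{thm-forms}, the set $\mathcal N$ contains $2+4\Z$ and $\pm4$. Since $\delta$ is additive and depends only on semisimplified reductions, \eqref{brauer} shows that if three of the four integers $i\pm1$, $i\pm p$ belong to $\mathcal N$, then so does the fourth. Let $4\,|\,n$ and take $i=n+1$. The integers $n+2$ and $n+1+p^*$ are congruent to $2$ modulo $4$. So $n\in\mathcal N$ if and only if $n+1-p^*\in\mathcal N$, which proves the first assertion.

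For $p=3,5,7,11,13$ we have $|p^*-1|=4,4,8,12,12$. In each case every multiple of $4$ is congruent to $0$ or $\pm4$ modulo $p^*-1$. \end{proof}

Since $V_d=U_{d+1}(f)$ for the newform $f$ of $E$, Theorem \ref{thmA} is the case $\xi=1$ of Theorems \ref{thm-forms} and \ref{thm-small}. We end with a consequence for ring class fields.

\begin{corollary}
In the setting of Theorem \ref{thmA}, let $d\equiv1\pmod4$.
\begin{enumerate}
\item If $H$ is a ring class field of $K$ whose conductor is divisible only by split primes, then $\dim H^1_f(H,V_d)\geq[H:K]$.
\item If $E$ has no complex multiplication, then there are infinitely many ring class characters $\chi$ of $p$-power order such that $\dim H^1_f(K,V_d\otimes\chi)=1$.
\end{enumerate}
\end{corollary}

\begin{proof} For each character $\chi$ of $\Gal(H/K)$, the integer $t(V_d\otimes\chi)=(d+1)/2$ is odd. So $H^1_f(K,V_d\otimes\chi)\neq0$ by Theorem \ref{thm-forms}, and summing over $\chi$ gives (1). If $E$ has no complex multiplication, then $V_d$ is absolutely irreducible over $K$, and (2) follows from Theorems \ref{thmA} and \ref{thmC}. \end{proof}

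\end{document}
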